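\documentclass{amsart}
\usepackage[body={6in, 8.5in}, a4paper]{geometry}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\font\russ=wncyr10
\def\sha{\hbox{\russ\char88}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ab}{\mathrm{ab}}
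\newcommand{\eins}{\boldsymbol{1}}

\begin{document}

\title[Rank one over non-abelian $p$-extensions]{On the equivariant Tamagawa number conjecture\\ for elliptic curves of rank one\\ over non-abelian $p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a semistable elliptic curve over $\QQ$ of analytic rank one and let $p$ be a good ordinary prime. Under explicit conditions on the pair $(E,p)$ alone, we show that every non-trivial finite $p$-group $G$ is the Galois group of infinitely many extensions $F/\QQ$ over which $E$ has rank one and for which the $p$-component of the equivariant Tamagawa number conjecture for $\bigl(h^1(E_{/F})(1),\ZZ[G]\bigr)$ holds. The main step is a non-commutative main conjecture for $E$ over the cyclotomic $\ZZ_p$-extension of $F$. It is proved without any hypothesis on Selmer groups or $\mu$-invariants, and without an Euler system over $F$.
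\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\QQ$ of conductor $N$ and let $F/\QQ$ be a finite Galois extension with group $G$. The equivariant Tamagawa number conjecture \cite[Conjecture 4]{BF} for $\bigl(h^1(E_{/F})(1),\ZZ[G]\bigr)$ refines the conjecture of Birch and Swinnerton-Dyer by prescribing the integral relations between the leading terms of all the twists $L(E,\psi,s)$ at $s=1$. We write eTNC$_p$ for its component at a prime $p$.

Burns, Macias Castillo and Wuthrich \cite{BMW} made eTNC$_p$ explicit and drew attention to its hardest case, in which $E(F)$ is infinite, $G$ is non-abelian and $p$ divides $|G|$. Under suitable local conditions they proved it for the Hilbert $p$-class field of an imaginary quadratic field when the Heegner point is not divisible by $p$. The approach by Heegner points has been taken further by Burns and Macias Castillo \cite{BM} and by Castella and Sano \cite{CS}, while Kato's Euler system gives access to abelian fields \cite{BSS, Kata}. For $F=\QQ$ the full formula in analytic rank at most one has recently been announced in \cite{OAI}.

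In the cases of positive rank reached by these methods the Sylow $p$-subgroup of $G$ is abelian, because the Euler systems involved live over abelian extensions of $\QQ$ or of an imaginary quadratic field. Our aim is to prove eTNC$_p$ in positive rank for arbitrary $p$-groups.

Call a prime $\ell\nmid pN$ \emph{neutral} if $\ell\equiv1\bmod p$ and $E(\FF_\ell)[p]=0$. Call a finite Galois $p$-extension of $\QQ$ \emph{admissible} if each prime that ramifies in it is neutral and has abelian decomposition group.

\begin{theorem}\label{main}
Let $E$ be a semistable elliptic curve over $\QQ$ and let $p\geq5$ be a prime satisfying the hypotheses {\rm(a)--(c)} of \S\ref{hyp}. Assume that $L(E,s)$ has a simple zero at $s=1$ and that the cyclotomic $p$-adic height on $E(\QQ)$ is non-zero.
\begin{enumerate}
\item[(i)] If $F$ is admissible and $L(E_{/F},s)$ has a simple zero at $s=1$, then eTNC$_p$ holds for $\bigl(h^1(E_{/F})(1),\ZZ[\Gal(F/\QQ)]\bigr)$.
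\item[(ii)] If $\sha(E_\QQ)[p]=0$, then every non-trivial finite $p$-group is the Galois group of infinitely many fields $F$ as in {\rm(i)}.
\end{enumerate}
\end{theorem}

\begin{remark}
For fixed $E$ the hypotheses (a)--(c) hold for a set of primes of density one. The $p$-adic height is conjectured never to vanish. This is not known in general, but it can be checked for a given pair $(E,p)$, and it is used only in the last lines of \S\ref{descent}. All the hypotheses hold for $y^2+y=x^3-x$ and $p=5$.
\end{remark}

\begin{remark}
If $G\neq1$, the module $E(F)\otimes\ZZ_p\cong\ZZ_p$ in Theorem~\ref{main} is not projective, unlike the Mordell-Weil groups in \cite[Theorem 1.1]{BMW}. The theorem gives congruences between the derivative $L'(E,1)$, divided by a N\'eron-Tate height, and the values $L(E,\psi,1)$ for representations $\psi$ of arbitrarily large dimension. A sign convention in the conjecture becomes relevant here; see \S\ref{descent}.
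\end{remark}

We deduce Theorem~\ref{main} from the following result, in which the rank is arbitrary. Here $\QQ_\infty$ is the cyclotomic $\ZZ_p$-extension, $\Gamma$ is its Galois group and $\cL_\Sigma(\rho)$ is the normalised value of $L(E,\rho,s)$ at $s=1$ defined in \eqref{Ldef}.

\begin{theorem}\label{mc}
Let $E$ be semistable and let $p\geq5$ satisfy {\rm(a)--(c)}. Let $F$ be admissible with group $G$ and let $\Sigma$ be the set of primes that ramify in $F$. Then the Pontryagin dual of $\Sel_{p^\infty}(E/F\QQ_\infty)$ has a square presentation matrix $\theta$ over $\ZZ_p[[G\times\Gamma]]$ such that
\[ \det\rho(\theta)=\cL_\Sigma(\rho) \]
for every Artin representation $\rho$ of $G\times\Gamma$.
\end{theorem}

In particular $L(E,\psi,1)\neq0$ if and only if the $\psi$-part of $\Sel_{p^\infty}(E/F)$ is finite. When the dual Selmer group is torsion, the class of $\theta$ is a non-commutative $p$-adic $L$-function and Theorem~\ref{mc} is the main conjecture of \cite{CFKSV, FK} for $F\QQ_\infty/\QQ$, normalised with global Gauss sums.

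Our starting point is the divisibility of Wan \cite{Wan} for Hilbert modular forms, which has also been combined with base change in \cite{BCS}. Applied to a cyclic extension, it sees only the product of the $L$-functions of all powers of a character. To separate the factors we adjoin tame variables in \S\ref{aux}. These are obtained by a limit over auxiliary primes, in the manner of Taylor and Wiles and of the horizontal $p$-adic $L$-functions of \cite{KN}. The primes are chosen by the methods of \cite{MR}, so that the reduction of the algebraic $L$-function is irreducible and has no symmetry under power maps; its leading coefficients are essentially Kurihara's numbers \cite{Kur}. In \S\ref{sep} a rigidity argument then gives the main conjecture for every abelian subquotient of $G$.

In \S\ref{nonab} we pass to $G$ with the integral logarithm, as Ritter and Weiss \cite{RW} and Kakde \cite{Kak} did for totally real fields. The congruences that this needs come from embedding $F$ in a larger field, and not from $q$-expansions. Theorem~\ref{main} is proved in \S\ref{special}. Its second part is a form of diophantine stability \cite{MR2}, and uses governing fields in a way suggested by \cite{Smi}.

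\section{Notations and setting}

We fix an arbitrary isomorphism $\CC\cong\CC_p$ and write $v$ for the $p$-adic valuation. We write $\cO$ for the valuation ring of a sufficiently large finite extension of $\QQ_p$ and $\varpi$ for a uniformiser. A bar denotes reduction modulo $\varpi$, and $a\sim b$ means that $a$ is a unit multiple of $b$. Characters of Galois groups have finite image, $\check\rho$ is the contragredient of $\rho$ and $\#$ is the involution of a group ring that inverts group elements. We fix a generator $\gamma$ of $\Gamma$ and put $T=\gamma-1$.

Let $\Omega_\pm$ be the real and imaginary N\'eron periods of $E$ and let $\alpha$ be the unit root of $x^2-a_px+p$. Frobenius elements are arithmetic. Let $\rho$ be an Artin representation of $G_\QQ$ that is unramified at $N$. We normalise $L(E,\rho,s)$ and the Galois-Gauss sum $\tau(\rho)$ so that for a Dirichlet character $\chi$ of conductor $f$ they are $\sum a_n\chi(n)n^{-s}$ and $\sum\chi(a)^{-1}e^{2\pi ia/f}$. Every $\rho$ that occurs below is a sum of representations induced from linear characters along towers of cyclic extensions, so $L(E,\rho,s)$ is entire by base change.

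Let $d_\pm$ be the multiplicity of $\pm1$ as an eigenvalue of complex conjugation on $\rho$ and let $f_p$ be the exponent of $p$ in its conductor. For $\ell\nmid pN$ we set
\begin{align*}
\varepsilon_\ell(\rho)&=\det\bigl(\ell^{-1}a_\ell-\Fr_\ell^{-1}-\ell^{-1}\Fr_\ell\bigm|\rho^{I_\ell}\bigr),\\
\varepsilon_p(\rho)&=\alpha^{-f_p}\det\bigl((1-\alpha^{-1}\Fr_p)(1-\alpha^{-1}\Fr_p^{-1})\bigm|\rho^{I_p}\bigr).
\end{align*}
Thus $\varepsilon_\ell$ is the inverse of the Euler factor at $s=1$, multiplied by the non-ramified characteristic of \cite{BMW}. For a finite set $\Sigma$ of primes not dividing $pN$ we put
\begin{equation}\label{Ldef}
\cL_\Sigma(\rho)=\frac{\tau(\rho)\,L(E,\rho,1)}{\Omega_+^{d_+}\,\Omega_-^{d_-}}\;\varepsilon_p(\rho)\prod_{\ell\in\Sigma}\varepsilon_\ell(\rho).
\end{equation}
This is multiplicative in direct sums. Unless indicated otherwise, $\Ind$ means induction to $G_\QQ$.

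\section{The hypotheses}\label{hyp}

Throughout, $E$ is semistable, $p\geq5$ and
\begin{enumerate}
\item[(a)] $E$ has good ordinary reduction at $p$, and $a_p\not\equiv\pm1\bmod p$;
\item[(b)] the homomorphism $G_\QQ\to\mathrm{Aut}(E[p])$ is surjective;
\item[(c)] $E[p]$ is ramified at each prime dividing $N$, and one such prime $q_0$ satisfies $q_0\not\equiv-1\bmod p$.
\end{enumerate}
By (b) the $p$-adic representation is also surjective.

We use an auxiliary imaginary quadratic field $K$ of discriminant less than $-4$, in which $q_0$ is inert and all other primes dividing $2pN$ split. In \S\S\ref{sel}--\ref{sep} every set $\Sigma$ consists of primes that split in $K$. Let $\epsilon_K$ be the quadratic character of $K$, put $E_1=E$ and let $E_2$ be the twist of $E$ by $\epsilon_K$. Let $K_\infty$ be the $\ZZ_p^2$-extension of $K$. We identify its Iwasawa algebra with $\ZZ_p[[T,U]]$, where $U$ is an anticyclotomic variable.

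The letter $L$ denotes a subfield of a finite Galois $p$-extension of $\QQ$ that is unramified outside such a set $\Sigma$. It is totally real of odd degree $d$. We put $M=LK$ and write $\Gamma_M\cong\ZZ_p^{d+1}$ for the Galois group of the compositum of the cyclotomic and anticyclotomic extensions of $M$. Over $M$ the representation $E[p]$ is still surjective and ramified at all bad places, and the reduction at $p$-adic places has no point of order $p$.

\section{Selmer complexes and modular elements}\label{sel}

\subsection{Presentations}
Let $k$ be $\QQ$, $K$ or $M$. Let $k'/k$ be unramified outside $\Sigma\cup\{p\}$, with Galois group $\cG$ the product of a finite $p$-group and a power of $\ZZ_p$. We write $\fX_\Sigma(k')$ for the dual of the $p^\infty$-Selmer group of $E$ over $k'$ with the local conditions above $\Sigma$ omitted.

\begin{lemma}\label{pres}\
\begin{enumerate}
\item[(i)] $\fX_\Sigma(k')$ has a square presentation matrix $\theta$ over $\ZZ_p[[\cG]]$. For a Galois subextension $k''$ the image of $\theta$ presents $\fX_\Sigma(k'')$, and every square presentation of $\fX_\Sigma(k'')$ arises in this way.
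\item[(ii)] For $\ell\notin\Sigma$ the module $\fX_{\Sigma\cup\{\ell\}}(k')$ has a block triangular presentation. Its diagonal blocks are $\theta$ and a matrix whose determinant at each $\rho$ is $\varepsilon_\ell(\Ind\rho)$.
\item[(iii)] If $\Sigma$ consists of neutral primes, then $\fX_\Sigma(k')$ is the usual dual Selmer group, and it is also presented by the transpose of $\theta^\#$.
\end{enumerate}
The same statements hold for $E_2$ when $k=\QQ$.
\end{lemma}

\begin{proof}
Consider the Selmer complex $C$ of $T_pE\otimes\ZZ_p[[\cG]]$ with the ordinary condition at $p$, the zero condition at $\Sigma$ and the unramified condition elsewhere \cite{Nek}, \cite[\S4.1]{FK}. By (c), at a bad place the inertial invariants of $T_pE$ commute with reduction and $H^1(I,T_pE)$ is torsion-free. So $C$ is perfect, it commutes with change of coefficients, and duality holds with no error term. By (a) it identifies $H^2(C)$ with $\fX_\Sigma(k')$. The residual complex has Euler characteristic zero, and by (b) it is acyclic outside degrees one and two. Thus $C$ is represented by a square matrix. Over a local ring any two presentations of a module of the same size are equivalent, and invertible matrices lift. This gives (i).

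Claim (ii) follows from the exact triangle that compares the zero and unramified conditions at $\ell$. Above a neutral prime all local cohomology of $E[p]$ vanishes. So in (iii) the complex $C$ is self-dual.
\end{proof}

\subsection{Modular symbols}
Let $f$ be the Hilbert newform attached to $E_{/L}$ and $\mathfrak m$ the corresponding maximal ideal of the Hecke algebra. Let $\mathcal Y$ be the Hilbert modular variety for $\mathrm{PGL}_2$ of level $\Gamma_0(N)$, and let $\mathcal H$ be $H^d_c(\mathcal Y,\ZZ_p)_{\mathfrak m}$ modulo torsion. The isotropy groups have order prime to $p$ and $\mathfrak m$ is not Eisenstein, so the cup product on $\mathcal H$ is perfect.

Let $\delta^\pm$ generate the part of the $f$-eigenspace of $\mathcal H$ on which all complex conjugations act by $\pm1$. Write the corresponding components of the class of $(2\pi i)^df\,dz$ as $\Omega_L^\pm\delta^\pm$. If $(f,f)$ is the Petersson norm on $\mathcal Y$, then up to a $p$-adic unit
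\begin{equation}\label{cup}
\Omega_L^+\Omega_L^-\,\langle\delta^+,\delta^-\rangle=(8\pi^2)^d(f,f).
\end{equation}

\begin{lemma}\label{modsym}
Let $(k,\epsilon)$ be $(L,\eins)$, $(L,\epsilon_K)$ or $(M,\eins)$. There is a constant $c\in\CC_p^\times$ such that, for every $\Sigma$ and every abelian pro-$p$ extension $k'/k$ unramified outside $\Sigma\cup\{p\}$, the numbers $\cL_\Sigma(\Ind\chi\epsilon)$ are the values at the characters $\chi$ of an element of $c\,\ZZ_p[[\Gal(k'/k)]]$. In the first two cases one can take $v(c)=v(\Omega_L^+/\Omega_+^d)$ and $v(c)=v(\Omega_L^-/\Omega_-^d)$ respectively.
\end{lemma}

\begin{proof}
This is the usual construction by modular symbols \cite{Manin, Har}; we recall why $c$ is independent of $\Sigma$. The newform over $k$ gives a compactly supported class of degree $d$, which is a period times an integral class. Integrating this one integral class over the torus cycles of conductor $\mathfrak a$ gives an element $\vartheta_{\mathfrak a}$ of the integral group ring of the ray class group. Assume that the primes $w$ above $\Sigma$ divide $\mathfrak a$ at most once. After stabilisation at $p$, Birch's formula and the Hecke relations give the value of $c\,\vartheta_{\mathfrak a}$ at $\chi\epsilon$ as
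\[ \cL_\emptyset(\Ind\chi\epsilon)\prod_w\bigl(a_w-\chi(w)-\chi(w)^{-1}\bigr), \]
where $w$ runs over those of these primes that divide $\mathfrak a$ and at which $\chi$ is unramified. Here $c$ is the ratio of periods, up to powers of $2$, $i$ and square roots of discriminants.

The factor at $w$ in \eqref{Ldef} exceeds the one above by $(Nw^{-1}-1)(a_w-\chi(w))$. The order of the inertia group at $w$ divides $Nw-1$. So the required element is an integral combination of the elements $c\,\vartheta_{\mathfrak a'}$, for $\mathfrak a'\mid\mathfrak a$, multiplied by norm elements of inertia groups.
\end{proof}

\subsection{Results from Iwasawa theory}\label{known}
We use the following four results, each stated in the case that we need.

\smallskip
(I) \emph{Let $F'/\QQ$ be an abelian $p$-extension unramified outside $\Sigma$. For each of $E_1$ and $E_2$ the element of Lemma~\ref{modsym} for $F'\QQ_\infty/\QQ$ generates the Fitting ideal of $\fX_\Sigma(F'\QQ_\infty)$.}

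That it lies in this ideal is Kataoka's equivariant form \cite{Kata} of Kato's divisibility \cite{Kato}. It applies because the representation is surjective, $p$ is not anomalous and the Tamagawa numbers are prime to $p$, and it does not assume $\mu=0$. The cofactor is a unit because its image in $\ZZ_p[[\Gamma]]$ is one, by Skinner and Urban \cite{SU}.

\smallskip
(II) \emph{The dual Selmer group of $E$ over the anticyclotomic $\ZZ_p$-extension of $K$ is finitely generated over $\ZZ_p$} (Pollack and Weston \cite{PW}; see also \cite{KPW}).

\smallskip
(III) \emph{Take $(k,\epsilon)=(M,\eins)$, $\Sigma=\emptyset$ and $\Gal(k'/M)=\Gamma_M$. Then the element of Lemma~\ref{modsym}, divided by $c$, divides a generator of the characteristic ideal of $\fX_\emptyset(k')$ in $\ZZ_p[[\Gamma_M]][1/p]$.}

This is \cite[Theorem 3]{Wan}, specialised to weight two as in \cite[\S3]{BCS}. Its hypotheses hold here. The prime $p$ is unramified in $L$, the primes above $p$ and those ramified over $\QQ$ split in $M$, and $M/L$ is ramified at a finite place. The inert part $q_0\cO_L$ of the level is a product of an odd number of primes, and $d$ is odd. Finally $f$ is a minimal lift of a surjective residual representation that is Steinberg at every bad place. We use (III) only after inverting $p$, so the choice of period in \cite{Wan} plays no role.

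\smallskip
(IV) Let $D$ be the totally definite quaternion algebra over $L$ of discriminant $q_0\cO_L$ and let $R$ be an Eichler order of level $N/q_0$. Let $\mathcal S$ be the localisation at $\mathfrak m$ of the $\ZZ_p$-valued functions on $D^\times\backslash\hat D^\times/\hat L^\times\hat R^\times$, with its perfect mass pairing. Let $\varphi$ generate the $f$-eigenspace. For a ring class character $\xi$ of $M$ let $P_\xi$ be the $\xi$-weighted sum of the values of $\varphi$ at the Gross points of the same conductor, taken modulo $\hat L^\times$. Fix a prime $\mathfrak p$ of $L$ above $p$. Then:
\begin{itemize}
\item $(\mathcal S/p)[\mathfrak m]$ has dimension one (Manning \cite[Theorem 1.1]{Man});
\item if $\xi$ has conductor $\mathfrak p^n$, then $N\mathfrak p^n\,L(E_{/M},\xi,1)$ is a $p$-adic unit multiple of $(8\pi^2)^d(f,f)\,P_\xi P_{\xi^{-1}}/\langle\varphi,\varphi\rangle$ (Cai, Shu and Tian \cite[Theorems 1.8 and 1.10]{CST});
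\item the theta element of $\varphi$ has $\mu$-invariant zero, so that $v(P_\xi)$ is arbitrarily close to $0$ for suitable ramified anticyclotomic characters $\xi$ of $\Gamma_M$ of $\mathfrak p$-power conductor (Hung \cite[Theorem 6.9]{Hung}).
\end{itemize}

\subsection{An inequality of periods}
For a related use of anticyclotomic Iwasawa theory to compare periods see \cite{LX}.

\begin{proposition}\label{period}
Suppose that the element of Lemma~\ref{modsym} for $MK_\infty/M$ generates the Fitting ideal of $\fX_\emptyset(MK_\infty)$. Then $v\bigl(\Omega_L^+\Omega_L^-/(\Omega_+\Omega_-)^d\bigr)\geq0$.
\end{proposition}

\begin{proof}
Write the element for $\Gamma_M$ as $c\,\mathcal M$, with $\mathcal M$ integral and not divisible by $p$. By (III) and Gauss's lemma, the image of $\mathcal M$ in $\ZZ_p[[T,U]]$ divides a generator of the Fitting ideal in the statement. Modulo $p$ this generator is a unit times the $d$-th power of the corresponding one for $K$, so it is non-zero by (II). The hypothesis now forces $v(c)=0$. Thus $\cL_\emptyset(\Ind\xi)$ is integral for every character $\xi$ of $\Gamma_M$.

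If $\xi$ is anticyclotomic of conductor $\mathfrak p^n$, then $v(\tau(\Ind\xi))=v(N\mathfrak p^n)$. So the last two parts of (IV) give
\[ v\Bigl(\frac{(8\pi^2)^d(f,f)}{\langle\varphi,\varphi\rangle(\Omega_+\Omega_-)^d}\Bigr)\geq0. \]
By \eqref{cup} it remains to show that $\langle\delta^+,\delta^-\rangle$ divides $\langle\varphi,\varphi\rangle$.

By (IV) and self-duality $\mathcal S$ is a cyclic Hecke module. So the endomorphism $x\mapsto\langle x,\varphi\rangle\varphi$ is given by an integral Hecke operator $t$. By (c) every eigenform in $\mathcal H$ is new, hence transfers to $D$. So $t$ acts on $\mathcal H$ as $\langle\varphi,\varphi\rangle$ times the projector to $f$. Choose $x\in\mathcal H$ with the same signs as $\delta^+$ and with $\langle x,\delta^-\rangle=1$. Then $tx=\langle\varphi,\varphi\rangle\langle\delta^+,\delta^-\rangle^{-1}\delta^+$ lies in $\mathcal H$, as required.
\end{proof}

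\section{Auxiliary primes}\label{aux}

In this section and the next we fix an admissible field $\tilde F$ with group $\tilde G$ and set of ramified primes $\Sigma_0$. We choose $K$ so that these primes split. The index $\nu$ is $1$ or $2$.

\subsection{The choice of primes}
Let $G_\QQ$ act on $\kappa=\FF_p[T]/(T^2)$ through $\Gamma$, let $\iota$ be the involution $T\mapsto-T$ and put $V_\nu=E_\nu[p]\otimes\kappa$. For $n\geq3$, a \emph{Kolyvagin prime of level $n$} is a prime $\ell\nmid pN$ outside $\Sigma_0$ such that $\Fr_\ell$ acts on $E[p^n]$ as $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and $\ell$ splits in $K$ into primes that are inert in the anticyclotomic $\ZZ_p$-extension.

For such a prime $H^1(\QQ_\ell,E_\nu[p])$ is a hyperbolic plane. Its isotropic lines are the unramified line and the transverse line, which is the kernel of restriction to $\QQ_\ell(\mu_\ell)$. This gives coordinates $u_\ell,t_\ell\colon H^1(\QQ_\ell,V_\nu)\to\kappa$ in which the unramified condition is $t_\ell=0$, the transverse condition is $u_\ell=0$ and the Tate pairing is $u_\ell(x)t_\ell(y)^\iota+t_\ell(x)u_\ell(y)^\iota$. On unramified classes $u_\ell$ is evaluation at Frobenius.

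Given Kolyvagin primes $\ell_1,\dots,\ell_r$ and $J\subseteq\{1,\dots,r\}$, let $S_\nu(J)$ be the group of classes in $H^1(\QQ,V_\nu)$ that are ordinary at $p$, transverse at $\ell_i$ for $i\in J$, and unramified elsewhere. Put $\cF_\nu=\{J:S_\nu(J)=0\}$ and write $\triangle$ for symmetric difference.

\begin{lemma}\label{primes}
Let $r=4+\sum_\nu\dim\Sel_p(E_\nu/\QQ)$. For each $n\geq3$ there are Kolyvagin primes $\ell_1,\dots,\ell_r$ of level $n$, and neutral primes $\ell'_1,\dots,\ell'_r\equiv1\bmod p^n$ outside $\Sigma_0$ and split in $K$, with the following properties.
\begin{enumerate}
\item[(i)] Let $\QQ^{(n)}$ be the compositum of the cyclic fields of degree $p^n$ with these $2r$ conductors. Its Galois group has a basis consisting of inertia generators $\sigma_i$ and Frobenius elements $\phi_i$ at the $\ell_i$, where $\phi_i$ is trivial on the field of conductor $\ell_i$.
\item[(ii)] There is $J_\nu\in\cF_\nu$, contained in $\{1,\dots,r-4\}$, such that $J_\nu\triangle\{r\}\notin\cF_\nu$ and $J_\nu\triangle\{i,r\}\in\cF_\nu$ for all $i<r$.
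\item[(iii)] There is $J^*_\nu$ such that $|S_\nu(J_\nu^*)|=p$ and $|J_\nu^*|-|J_\nu|$ is odd.
\item[(iv)] $\cF_1\neq\cF_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $\ell_i'$ first, with Frobenius $-1$ on $E[p^n]$. Property (i) will hold if $\Fr_{\ell_i}$ generates the group of the field of conductor $\ell_i'$ and is trivial on the other $r-1$ such fields. All conditions on $\ell_i$ so far concern its Frobenius in a finite Galois extension $\Omega$, which is generated by these fields, $E[p^n]$ and the first anticyclotomic layer of $K$. They are compatible by (b).

Suppose given classes in $H^1(\QQ,V_1)$ and $H^1(\QQ,V_2)$ that are linearly independent modulo $T$. Then their coordinates $u_{\ell_i}$ can also be prescribed. Indeed $\Gal(\Omega/\QQ)$ contains the scalar $-1$, so restriction to $G_\Omega$ is injective. The image of $G_\Omega$ under all the classes is a Galois submodule of a sum of copies of $V_1$ and $V_2$. It is a $\kappa$-submodule, by the action of the scalar $1+p$. It is everything modulo $T$, since $E_1[p]$ and $E_2[p]$ are absolutely irreducible and not isomorphic. So it is everything, and Chebotarev's theorem applies. The same holds for classes with coefficients in $E_\nu[p]$.

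If a class in a self-dual Selmer group of $E_\nu[p]$ has $u_\ell\neq0$, then by global duality the transverse condition at $\ell$ lowers the dimension by one. We can therefore choose $\ell_1,\dots,\ell_{r-4}$ and sets $J_\nu$ for which these Selmer groups vanish, and then $S_\nu(J_\nu)=0$. If $S_2(J_1)=0$ we take $J_2=J_1$.

Fix $\nu$ and interchange $u$ and $t$ at the primes in $J_\nu$. By global duality there is for each $i$ a unique class $x_i$ that satisfies the conditions defining $S_\nu(J_\nu)$ away from $\ell_i$ and has $t_{\ell_i}(x_i)=1$. Put $c_{ki}=u_{\ell_k}(x_i)$. Reciprocity gives $c_{ki}=-c_{ik}^\iota$, so $c_{ii}\in T\kappa$. Moreover $S_\nu(J_\nu\triangle J)$ is the kernel of $(c_{ki})_{k,i\in J}$.

When choosing each of the last four primes $\ell_k$ we may prescribe $c_{ki}$ for $i<k$, for both values of $\nu$. For both we take
\[ c_{r-1,r-3}=1,\qquad c_{r,r-1}=1+T,\qquad c_{r,i}=1\quad(i<r-1). \]
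This gives (ii). If some $c_{ii}$ is non-zero, then (iii) holds with $J_\nu^*=J_\nu\triangle\{i\}$. Otherwise the minor indexed by $\{r-3,r-1,r\}$ is $\pm2T$, which again gives (iii). Finally we take $c_{r-2,r-3}$ to be $1$ for $\nu=1$ and $0$ for $\nu=2$. Then either $J_1$ or $J_1\triangle\{r-3,r-2\}$ lies in $\cF_1$ and not in $\cF_2$.
\end{proof}

\subsection{Passage to the limit}\label{limit}
Let $\cA$ be the free $\ZZ_p$-module on symbols $\sigma_i,\phi_i$, so that $\Gal(\QQ^{(n)}/\QQ)=\cA/p^n$. Put $X_i=\sigma_i-1$ and $Y_i=\phi_i-1$. Let $\Sigma_n$ be the union of $\Sigma_0$ and the $2r$ primes of level $n$.

Fix presentations of $\fX_{\Sigma_0}$ for $E_1$ and $E_2$ over $\tilde F\QQ_\infty/\QQ$, and for $E$ over $\tilde FK_\infty/K$. We enlarge each of them by Lemma~\ref{pres}. First add the blocks for the $\ell_i'$ and lift to the extension ramified at these primes. Then add the blocks for the $\ell_i$ and lift to the compositum with $\QQ^{(n)}$. This gives presentations of $\fX_{\Sigma_n}$ whose size is independent of $n$.

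By compactness there is a sequence of levels along which the sets in Lemma~\ref{primes} are constant, and along which these matrices, the Euler factors at the auxiliary primes and the elements of Lemma~\ref{modsym} for all $L\subseteq\tilde F$ converge. Every character $\psi$ of $\tilde G$ is a sum of monomial characters. So we obtain elements
\[ b_\nu(\psi)\in\cO[[\cA]][[T]],\qquad B(\psi)\in\cO[[\cA]][[T,U]] \]
as the determinants at $\psi$ of the three limit matrices, and their analytic counterparts $a_\nu(\psi)$ and $A(\psi)$, which lie in the same rings up to constant factors. All are multiplicative in $\psi$.

For a subgroup $H$ of $\tilde G$, the series $b_\nu(\Ind\chi)$, with $\chi$ a linear character of $H$, are the values of one element $b_{\nu,H}$ of $\ZZ_p[H^\ab][[\cA]][[T]]$. Likewise the $a_\nu(\Ind\chi)$ are the values of an element $a_{\nu,H}$ of $c_{\nu,H}\ZZ_p[H^\ab][[\cA]][[T]]$, where $c_{\nu,H}$ is the constant of Lemma~\ref{modsym} for $L=\tilde F^H$.

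Put $\beta_\nu=\bar b_\nu(\eins)\in\FF_p[[X,Y,T]]$. Since $\tilde G$ is a $p$-group, each of its representations is unipotent modulo $\varpi$. We thus have
\begin{equation}\label{basic}
A(\psi)|_{U=0}=a_1(\psi)a_2(\psi),\qquad B(\psi)|_{U=0}\sim b_1(\psi)b_2(\psi),\qquad \bar b_\nu(\psi)=\beta_\nu^{\psi(1)}.
\end{equation}
Call a series \emph{regular} if it is non-zero modulo $(\varpi,X,Y,T)$, so that it is a unit times a Weierstrass polynomial in $U$. Each $B(\psi)$ is regular, by (II) and the anticyclotomic condition on Kolyvagin primes.

\subsection{The series $\beta_\nu$}
For $j\in\ZZ_p$ let $[j]$ be the substitution $g\mapsto g^j$ on $\cA$, fixing $T$. For $s\in\Hom(\cA,\ZZ_p)$ let $s^*$ be the substitution $g\mapsto(1+z)^{s(g)}$.

\begin{proposition}\label{beta}\
\begin{enumerate}
\item[(i)] $\beta_\nu|_{T=0}$ is irreducible in $\bar\FF_p[[X,Y]]$ and has order at least two. In particular $\beta_\nu$ is irreducible.
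\item[(ii)] If $j\neq0$ and $\beta_\nu$ divides $[j]\beta_{\nu'}$, then $\nu=\nu'$ and $j=1$.
\item[(iii)] For all $s$ in a non-empty open set of surjective homomorphisms, $s^*\beta_\nu$ does not divide any power of $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Euler factor at $\ell_i$ converges to a unit times $Y_i^2$. So $b_\nu(\eins)$ lies in $(X_i,Y_i^2)$ for each $i$, by Lemma~\ref{pres}(ii). Every monomial in it is therefore divisible by one of
\[ m_J=\prod_{i\in J}X_i\prod_{i\notin J}Y_i^2. \]
Give $X_i$, $Y_i$ and $T$ the weights $2$, $1$ and $0$. The part of $\beta_\nu$ of the least possible weight $2r$ is $\sum_J\delta_{\nu,J}(T)\,m_J$. We claim that
\begin{equation}\label{kur}
\delta_{\nu,J}(0)\neq0\iff J\in\cF_\nu,\qquad\text{and}\qquad \mathrm{ord}_T\,\delta_{\nu,J^*_\nu}=1.
\end{equation}

To see this take $\cO=\ZZ_p[\zeta_{p^2}]$ and $\varpi=\zeta_{p^2}-1$. Let $\xi$ send $\gamma$ to $\zeta_{p^2}$, the $\sigma_i$ with $i\in J$ to $\zeta_p$, and the other basis elements to $1$. Put $W=E_\nu[p^\infty]\otimes\cO(\xi)$, so that $W[\varpi^2]=V_\nu$. In $b_\nu(\eins)$ set $X_i=0$ and divide by $Y_i^2$ for each $i\notin J$, and then evaluate at $\xi$. The result is $(\zeta_p-1)^{|J|}$ times an element that reduces to $\delta_{\nu,J}$ in $\cO/\varpi^2=\kappa$. It is a limit of generators of the Fitting ideals of the dual Selmer groups of $W$ relaxed at $J$.

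For $i\in J$ the groups $H^0(\QQ_{\ell_i},W)$ and $H^1(\QQ_{\ell_i},W)$ have the same length as $\cO/(\zeta_p-1)$. By global duality, relaxing the condition at $\ell_i$ therefore multiplies the Fitting ideal by $\zeta_p-1$. The kernel of $H^1(\QQ_{\ell_i},V_\nu)\to H^1(\QQ_{\ell_i},W)$ is the transverse line, because an invariant of $W$ can be divided by $\varpi^2$ within the invariants of $\phi_i$. Hence $\Sel(\QQ,W)[\varpi^2]=S_\nu(J)$, and \eqref{kur} follows.

(i) The order is at least $r$. It suffices to show that the initial form $\sum_{J\in\cF_\nu}\delta_{\nu,J}(0)m_J$ is irreducible. It is homogeneous of weight two in each pair $(X_i,Y_i)$, and by Lemma~\ref{primes}(ii) it involves every $X_i$. So a factorisation would partition $\{1,\dots,r\}$ into two non-empty parts and express $\cF_\nu$ as a product of families on these parts. Take $i$ in the part not containing $r$. Since $J_\nu$ and $J_\nu\triangle\{i,r\}$ belong to $\cF_\nu$, so would $J_\nu\triangle\{r\}$. This is false.

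(ii) Write $j=p^ej'$ with $j'$ a unit. Then $[j]\beta_{\nu'}$ is the $p^e$-th power of $([j']\beta_{\nu'})(X,Y,T^{1/p^e})$. By (i) this series and $\beta_\nu$ are irreducible over $\FF_p[[T^{1/p^e}]]$, so they are associates. Comparing initial forms gives a unit $w$ such that
\[ \delta_{\nu,J}(T)=w\,j'^{\,-|J|}\,\delta_{\nu',J}(T^{1/p^e})\qquad\text{for all }J. \]
By \eqref{kur} and Lemma~\ref{primes}(iv) we get $\nu=\nu'$, and $J=J_\nu^*$ gives $e=0$. The sets $J_\nu$, $J_\nu\cup\{r-1,r\}$ and $J^*_\nu$ then show that $j\equiv1\bmod p$.

If $j\neq1$, the irreducible hypersurface $\beta_\nu|_{T=0}=0$ in the formal torus is stable under an open subgroup of $\ZZ_p^\times$. By Chai's rigidity theorem \cite{Chai} it is then a formal subtorus. But it is singular by (i).

(iii) Take $s$ congruent modulo $p$ to the homomorphism that is $1$ on all $\phi_i$ and on the $\sigma_i$ with $i\in J_\nu^*$, and $0$ on the other $\sigma_i$. Then $s^*m_{J}$ has strictly least order for $J=J_\nu^*$. So $s^*\beta_\nu$ is a power of $z$ times a series congruent to $\delta_{\nu,J^*_\nu}(T)$ modulo $z$. By \eqref{kur} this coefficient is neither zero nor a unit.
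\end{proof}

\section{Separation of characters}\label{sep}

\subsection{The abelian subquotients}

\begin{theorem}\label{abelian}
For each subgroup $H$ of $\tilde G$ one has $a_{\nu,H}\sim b_{\nu,H}$ in $\ZZ_p[H^\ab][[\cA]][[T]]$, and $A(\Ind\chi_0)\sim B(\Ind\chi_0)$ for every linear character $\chi_0$ of $H$.
\end{theorem}

\begin{proof}
We use induction on the index $d$ of $H$. Put $L=\tilde F^H$ and $\pi=\Ind_H^{\tilde G}\eins$.

We first show that $a_{\nu,H}$ is integral and that $a_\nu(\pi)\sim b_\nu(\pi)$. For $H=\tilde G$ this follows from (I). Otherwise $H$ is normal of index $p$ in a subgroup $H'$. Taking the product over the characters of $H'/H$, the inductive hypothesis gives $a_\nu(\pi)\sim b_\nu(\pi)$ over $\ZZ_p$ and $A(\pi)\sim B(\pi)$. As $\bar b_\nu(\pi)\neq0$, the first relation shows that $c_{\nu,H}\in\QQ_p$ and $v(c_{\nu,H})\leq0$. In the second relation set $X=Y=0$ and cancel the Euler factors, which are non-zero. This gives the hypothesis of Proposition~\ref{period}, whence $v(c_{1,H}c_{2,H})\geq0$. So both constants are units.

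Now let $\chi_0$ have order dividing $p^k$, with $k\geq1$, and put $\psi=\Ind\chi_0$. Integrality gives
\begin{equation}\label{abar}
\bar a_\nu(\psi)=\bar a_\nu(\pi)\sim\beta_\nu^d.
\end{equation}
By \eqref{basic} for $\pi$, the constant of Lemma~\ref{modsym} for $M$ lies in $\QQ_p$.

Let $\chi$ be a character of $\cA$ of order $p^m\geq p^k$. At each large level apply (III) to the cyclic extension of $L$ cut out by $\chi_0\chi$. Project to $\ZZ_p[[T,U]]$ and multiply both sides by the Euler factors at $\Sigma_n$. By Gauss's lemma and compactness, a divisibility after inverting $p$ passes to the limit unless the divisor tends to zero. So Proposition~\ref{rigid} below applies to $A=A(\psi)$ and $B_j=B(\Ind\chi_0^j)$, and it gives $A(\psi)\sim B(\psi)$.

Setting $U=0$ we find $a_1(\psi)a_2(\psi)\sim b_1(\psi)b_2(\psi)$. The series $\beta_1$ and $\beta_2$ are coprime, so \eqref{basic}, \eqref{abar} and unique factorisation give $a_\nu(\psi)\sim b_\nu(\psi)$. As this holds for every $\chi_0$, the quotient $a_{\nu,H}/b_{\nu,H}$ has at worst a power of $p$ as denominator. But $b_{\nu,H}$ is not a zero divisor modulo $p$, because its augmentation is $\beta_\nu^d\neq0$. So the quotient is integral. It is a unit because its augmentation is one.
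\end{proof}

\begin{corollary}\label{units}
Let $\theta$ be the fixed presentation of $\fX_{\Sigma_0}(\tilde F\QQ_\infty)$. There is a $G_{\QQ_p}$-equivariant homomorphism $u$ from the virtual characters of $\tilde G\times\Gamma$ to $\bar\ZZ_p^\times$ such that
\[ \cL_{\Sigma_0}(\rho)=u(\rho)\det\rho(\theta) \]
for all representations $\rho$. For each subgroup $H$ of $\tilde G$ the numbers $u(\Ind\chi)$, with $\chi$ a linear character of $H\times\Gamma$, are the values of a unit $u_H$ of $\ZZ_p[[H^\ab\times\Gamma]]$.
\end{corollary}

\begin{proof}
Define $u$ by setting $X=Y=0$ in the unit $a_1(\psi)/b_1(\psi)$. To obtain the identity, first set $X=0$ in $a_1(\psi)$ and $b_1(\psi)$ and cancel the common non-zero Euler factors at the $\ell_i$. Then set $Y=0$ and cancel those at the $\ell_i'$.
\end{proof}

\subsection{A rigidity result}
We write the character group $\hat\cA=\Hom(\cA,\QQ_p/\ZZ_p)$ additively. For a series $Q$ and $\chi\in\hat\cA$, the specialisation $Q(\chi)$ is a series in $T$ and $U$. A translate $Q(\,\cdot+t)$ by $t\in\hat\cA$ has the same reduction as $Q$.

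\begin{proposition}\label{rigid}
Let $A\in\cO[[\cA]][[T,U]][1/p]$ and let $B_j\in\cO[[\cA]][[T,U]]$, for $j\in\ZZ/p^k$, be regular. Assume that $A|_{U=0}$ and all $B_j|_{U=0}$ are integral with reduction $\sim(\beta_1\beta_2)^d$. Assume that for each $\chi$ of order $p^m\geq p^k$ the first of the products
\[ \prod_{j\in\ZZ/p^m,\ j\equiv1\ (p^k)}A(j\chi)\qquad\text{and}\qquad\prod_{j\in\ZZ/p^m}B_j(j\chi) \]
is zero or divides the second after inverting $p$. Then $A$ is integral and $A\sim B_1$.
\end{proposition}

\begin{proof}
Let $\cQ$ be the set of prime factors, other than $\varpi$, of $A$ and the $B_j$. Their number is bounded independently of $\cO$, so we may assume that they stay prime over all finite extensions. Call $Q'\in\cQ$ \emph{good} if it is regular and $\bar Q'|_{U=0}$ divides a power of $\beta_1\beta_2$. The factors of the $B_j$ are good. We shall use the following fact twice.
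\begin{itemize}
\item[$(*)$] Let $Q'$ be good and let $g$ be part of a basis of $\cA$. Then no non-zero series in $T$ and $U$ shares a factor with $Q'(\chi')$ for every $\chi'$ in a coset of the annihilator of $g$.
\end{itemize}
Otherwise the resultant with respect to $U$ vanishes identically on this coset. Then a translate of $Q'$ is divisible modulo $g-1$ by a non-unit series in $T$ and $U$. So $g-1$ divides $\bar Q'|_{T=U=0}$, contrary to Proposition~\ref{beta}(i).

Below, $s\colon\cA\to\ZZ_p$ is surjective and \emph{generic}, meaning that it avoids the zeros of finitely many non-zero polynomials that depend only on $\cQ$. We put $\chi=p^{-m}s$ with $m$ large in terms of $s$. In particular $s^*A\neq0$, so $A(j\chi)\neq0$ for all units $j$.

\smallskip\noindent
\emph{Step 1. Let $Q,Q'\in\cQ$ with $Q'$ good. If $Q(\chi)$ and $Q'(j\chi)$ have a common factor, then $Q$ divides $Q'(j_0\,\cdot+t)$ for some $j_0\in\ZZ_p$, where $t=(j-j_0)\chi$ has order bounded independently of $m$.}

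The pairs $(\xi,\xi')\in\hat\cA^2$ for which $Q(\xi)$ and $Q'(\xi')$ have a common factor are the common zeros of the coefficients of a resultant. By Monsky's theorem \cite[Theorem 2.6]{Mon}, the zeros of a power series at $p$-power roots of unity form a finite union of cosets of subtori. So our set of pairs is a finite union of sets given by an equation $\lambda\xi-\lambda'\xi'=\epsilon$, where $\lambda$ and $\lambda'$ are matrices over $\ZZ_p$. Consider one that contains $(\chi,j\chi)$.

By $(*)$ the matrix $\lambda'$ has rank at least two. If $\lambda s$ and $\lambda's$ were independent, then $p^{-m}(\lambda s-j\lambda's)=\epsilon$ would be impossible for large $m$. As $s$ is generic, these vectors are therefore dependent for every $s$. Since $\lambda'$ has rank at least two, this implies that $\lambda=j_0\lambda'$ for some $j_0\in\QQ_p$.

The equation now reads $p^{-m}(j_0-j)\lambda's=\epsilon$, with $\lambda's\neq0$. So $j_0\in\ZZ_p$ and $t$ has bounded order. The set contains $(\xi,j_0\xi+t)$ for every $\xi$. Hence the resultant of $Q$ and $Q'(j_0\,\cdot+t)$ vanishes identically, and Step 1 follows.

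\smallskip\noindent
\emph{Step 2. Every factor $Q\in\cQ$ of $A$ is good.}

The series $\bar Q|_{U=0}$ is zero or a non-trivial divisor of $(\beta_1\beta_2)^d$. In both cases it is divisible by some $\beta_\nu$. The set of $s$ with $s^*\bar Q\neq0$ is open, and it is dense, as one sees by adding rapidly increasing powers of $p$ to the coordinates of $s$. So by Proposition~\ref{beta}(iii) we can choose a generic $s$ for which $s^*\bar Q$ is neither zero nor a unit times a power of $z$.

Expand $s^*\bar Q$ in $T$ and $U$. Some coefficient has smaller order in $z$ than the constant one. Since $m$ is large, the same coefficient of $Q(\chi)$ has smaller valuation than the constant one. So $Q(\chi)$ is not a unit after inverting $p$, and it shares a factor with some $B_j(j\chi)$. By Step 1, $Q$ divides $Q'(j_0\,\cdot+t)$ for a good $Q'$. In particular $Q$ is regular.

If $j_0\neq0$, then $\bar Q|_{T=U=0}\neq0$ and $Q$ is good. If $j_0=0$, then up to a unit $Q$ is a series in $T$ and $U$ alone, and $Q^{p^{m-k}}$ divides $\prod_jB_j(j\chi)$. In this case $\bar Q|_{T=U=0}=0$, so every application of Step 1 to $Q$ has $j_0=0$. Thus $Q$ divides $B_j(j\chi)$ only if $j\chi$ has bounded order. This allows a bounded number of $j$, each with bounded multiplicity, which is a contradiction.

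\smallskip\noindent
\emph{Step 3. Conclusion.}

By Step 2 and the assumption on $A|_{U=0}$, the series $A$ is integral and not divisible by $\varpi$. For a prime series $Q$ let $n(Q)$ be its multiplicity in $B_1$ minus its multiplicity in $A$.

Step 1 now applies to all pairs in $\cQ$, and Proposition~\ref{beta}(ii) shows that always $j_0=1$. So $Q(\chi)$ and $Q'(j\chi)$ have a common factor only if $Q'\sim Q(\,\cdot-t)$ with $t=(j-1)\chi$ of bounded order. In that case $j\equiv1\bmod p^k$ and $Q'(j\chi)\sim Q(\chi)$. Compare the multiplicities of a prime factor of $Q(\chi)$ in the two products. We find that the sum of $n$ over the translates of $Q$ by $(\QQ_p/\ZZ_p)s$ is non-negative.

On the other hand $\sum_Qn(Q)\,\mathrm{ord}(\bar Q|_{U=0})=0$, and these orders are positive and invariant under translation. Hence all the sums over translates vanish.

Fix $Q\in\cQ$. Let $Z\subseteq\hat\cA$ be the stabiliser of the ideal $(Q)$ and $Z^\perp\subseteq\cA$ its annihilator. By $(*)$, applied to the series $Q(0)$, the rank of $Z^\perp$ is at least two. The finite sum
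\[ \hat n(g)=\sum_{t\in\hat\cA/Z}n\bigl(Q(\,\cdot-t)\bigr)\,e^{2\pi i\,t(g)} \]
is a locally constant function on $Z^\perp$. It vanishes whenever $s(g)=0$ for some generic $s$. A non-zero polynomial vanishes on only finitely many hyperplanes, so this covers every $g$ outside finitely many lines. These $g$ are dense in $Z^\perp$. So $\hat n=0$, and $n(Q)=0$.
\end{proof}

\section{Non-abelian congruences}\label{nonab}

Let $F$, $G$ and $\Sigma$ be as in Theorem~\ref{mc}. Choose a decomposition group $D_q\subseteq G$ for each $q\in\Sigma$. These groups generate $G$, since they generate $G^\ab$. Let $\Phi$ be their free pro-$p$ product, with its surjection onto $G$.

\subsection{Class functions}
A \emph{special set} in $\Phi$ is a coset $C=gH'$, where $H'\trianglelefteq H$ are open subgroups, $g\in H$, the group $H/H'$ is abelian, and $C\cap xCx^{-1}=\emptyset$ for all $x\notin H$. Then $\Ind_H^\Phi1_C$ is the indicator function of the union of the conjugates of $C$.

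\begin{lemma}\label{classfn}
The inflation to $\Phi$ of any $\ZZ$-valued class function on $G$ is an integral combination of functions $\Ind_H^\Phi1_C$ with $C$ special.
\end{lemma}

\begin{proof}
The group $\Phi$ is virtually free. Its non-trivial torsion elements are conjugate into the $D_q$ and have finite centralisers \cite{HR}. Its torsion-free closed subgroups are free, by Serre's theorem on cohomological dimension.

We first show that an element $g$ of infinite order lies in arbitrarily small special sets. Its centraliser $Z$ is torsion-free, hence free. It has non-trivial centre, so it is topologically generated by one element $h$. By compactness there is a torsion-free open subgroup $H_0\supseteq Z$ such that $h$ is non-zero in $H_0^\ab/p$. Let $H_1\subseteq H_0$ be an open normal subgroup of $\Phi$ so small that $[x,g]\in H_1$ implies $x\in H_0$. Put $H=ZH_1$, so that $[H,H]\subseteq H_1$.

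Suppose that $x\notin H$ conjugates an element of $g[H,H]$ into $g[H,H]$. Then $x\in H_0$. Let $W=\langle H,x\rangle$ and let $W'$ be a subgroup of index $p$ in $W$ that contains $H$. The image of $g$ in $W'^{\ab}$ is fixed by $x$. This group is torsion-free, so the image of $h$ is fixed too. But $h$ and $x$ are part of a basis of the free group $W$ whose other members lie in $W'$. So $h$ and $xhx^{-1}$ are distinct members of the Schreier basis of $W'$, which is a contradiction. By compactness $gH'$ is therefore special for every sufficiently small open subgroup $H'\supseteq[H,H]$.

By Mackey's formula the functions $\Ind_H^\Phi1_C$ span a ring. It contains the indicator functions of the cosets of $[\Phi,\Phi]$. It separates any two elements whose images in $G$ are not conjugate. If one of them has infinite order, this follows from the above. If both are torsion, their images in $\Phi^\ab=\prod D_q$ are distinct, because the $D_q$ are abelian. By compactness the ring contains the indicator function of the preimage of each conjugacy class of $G$.
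\end{proof}

\subsection{Embedding problems}

\begin{lemma}\label{embed}
Let $P\to G'$ be a surjection of finite $p$-groups and let $\varphi\colon G_\QQ\to G'$ cut out an admissible field. Suppose that at each ramified prime the restriction of $\varphi$ to a decomposition group lifts to $P$ with abelian image. Then $\varphi$ has a lift to $P$ that cuts out an admissible field.
\end{lemma}

\begin{proof}
This is the argument of Scholz and Reichardt \cite[\S2.1]{Ser}. We lift through central extensions of order $p$. At each stage we keep a finite set $S$ of neutral primes containing the ramified ones, and at each of them a local lift to $P$ with abelian image.

The obstruction to the next step is locally trivial, hence trivial. Twisting a lift by a Dirichlet character, we can make it unramified outside $S$ and equal to the chosen local lifts on inertia. What remains is an unramified discrepancy at each prime in $S$.

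Let $F'$ be the field cut out at the current stage. The fields $F'(\mu_{|P|})$, $\QQ(\mu_p,S^{1/p})$ and $\QQ(E[p])$ are linearly disjoint over $\QQ(\mu_p)$. So the discrepancies can be removed by a character of order $p$ whose conductor is a prime $\ell$ that splits in $F'(\mu_{|P|})$ and has Frobenius $-1$ on $E[p]$. This prime is neutral. The new local homomorphism at $\ell$ has image of order $p$, and it lifts to $P$ with cyclic image because $\ell\equiv1\bmod|P|$. We add $\ell$ to $S$ and continue.
\end{proof}

\subsection{The proof of Theorem~\ref{mc}}
Choose a finite quotient $P$ of $\Phi$, lying above $G$, in which all the special sets needed in Lemma~\ref{classfn} are defined. Each $D_q$ lifts to $P$. So Lemma~\ref{embed} gives an admissible field $\tilde F\supseteq F$ with group $\tilde G\subseteq P$.

Let $u$ be as in Corollary~\ref{units}, regarded by restriction as a function on characters of $P\times\Gamma$. By Mackey's formula it is given by a unit $u_H$ for every subgroup $H$ of $P$. Fix $n$ and put $\cG=G\times\Gamma/\Gamma^{p^n}$. We say that a function on the characters of $\cG$ is a \emph{determinant} if it has the form $\rho\mapsto\det\rho(w)$ with $w\in\ZZ_p[\cG]^\times$.

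Extend $\log u$ linearly to class functions. Put $(\Psi f)(g)=f(g^p)$ and
\[ x(f)=\log u(f)-p^{-1}\log u(\Psi f). \]
For a determinant, the functional formed in this way is the integral logarithm of Oliver and Taylor. Its values on $\ZZ$-valued class functions lie in $\ZZ_p$. Conversely, a functional with this property comes from a determinant as soon as its restriction to functions on the abelianisation does \cite[Theorems 6.2 and 6.6]{Oli}.

Let $C\subseteq H$ be special. If $y^p\in C$, then $y^p\in C\cap yCy^{-1}$, so $y\in H$. Thus for $f=1_{C\times\{\gamma'\}}$, with $\gamma'\in\Gamma/\Gamma^{p^n}$, induction from $H$ commutes with $\Psi$. It follows that $x(\Ind f)$ is the value at $f$ of the integral logarithm of $u_H$, and so lies in $\ZZ_p$. By Lemma~\ref{classfn}, $x$ is integral on all $\ZZ$-valued class functions of $\cG$. On $\cG^\ab$ it comes from $u_P$.

So on $\cG$ we can write $u$ as a determinant times a function $u'$ with $\log u'(f)=p^{-1}\log u'(\Psi f)$. Iterating until $\Psi^ef$ is constant gives $\log u'=0$. Thus $u'$ takes values in roots of unity, and we may assume that $u'(\eins)=1$. The existence of the $u_H$ gives $u(\rho)\equiv u(\eins)^{\dim\rho}$ modulo $\varpi$, by induction on the index of $H$. The same congruence holds for determinants. So the values of $u'$ have $p$-power order, and Galois equivariance gives $u'(\check\rho)=u'(\rho)^{-1}$.

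We remove $u'$ by means of the functional equations. By Lemma~\ref{pres}(iii), the functions $\det\check\rho(\theta)$ and $\det\rho(\theta)$ differ by a determinant. The same holds for $\cL_{\Sigma_0}(\check\rho)$ and $\cL_{\Sigma_0}(\rho)$. Indeed $\varepsilon_p$ is symmetric, and replacing $\rho$ by $\check\rho$ multiplies $\tau(\rho)L(E,\rho,1)$ by $w_E^{\dim\rho}\det\rho(N)^{-1}$, where $w_E$ is the root number. For $\ell\in\Sigma_0$ let $I$ be the inertia group, $e_I$ its idempotent and $\phi$ a Frobenius element. Put $y=\ell^{-1}a_\ell-\phi^{-1}-\ell^{-1}\phi$, which is a unit as $\ell$ is neutral. Then $\varepsilon_\ell(\check\rho)/\varepsilon_\ell(\rho)$ is the determinant at $\rho$ of
\[ 1+(1-\ell^{-1})\,e_I\,(\phi^{-1}-\phi)\,y^{-1}. \]
This is a unit of $\ZZ_p[\cG]$, because $|I|$ divides $\ell-1$ when the decomposition group is abelian.

Consequently $u'^2$ agrees with a determinant at all $\rho$ for which $\det\rho(\theta)\neq0$. As $u'$ has odd order, so does $u'$. The factors $\varepsilon_\ell$ for $\ell\in\Sigma_0\setminus\Sigma$ are determinants as well. We obtain a unit $w$ with
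\[ \cL_\Sigma(\rho)=\det\rho(w)\det\rho(\theta) \]
for all representations $\rho$ of $\cG$. By compactness one unit $w$ of $\ZZ_p[[G\times\Gamma]]$ works for every $n$. Multiplying a row of $\theta$ by $w$ gives the required presentation. \qed

\section{The case of rank one}\label{special}

\subsection{The proof of Theorem~\ref{main}(i)}\label{descent}
All twists are entire and $L(E,1)=0$, so $L(E,\psi,1)\neq0$ for each irreducible $\psi\neq\eins$. The field $F$ is totally real of odd degree. By Zhang's theorem \cite[Theorem A]{Zha}, $E(F)$ has rank one and $\sha(E_F)$ is finite. So the hypotheses (a)--(i) of \cite{BMW} hold.

Let $\theta$ represent the Selmer complex over $F\QQ_\infty$. By (a), its image over $\ZZ_p[G]$ represents the finite support complex of \cite[\S4.2]{BMW}. Let $\lambda$ be the automorphism obtained from this matrix and the N\'eron-Tate height $h_\infty$ as in \cite[\S4.1]{BMW}. Let $\cL^\star(\psi)$ be defined like $\cL_\Sigma(\psi)$, but with the leading term in place of the value and without the factor $\varepsilon_p$. By \cite[Theorem 5.1]{BMW}, eTNC$_p$ asserts that for each isomorphism $\CC\cong\CC_p$ the function
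\[ \psi\longmapsto\cL^\star(\psi)/\det\psi(\lambda) \]
is the determinant of a unit of $\ZZ_p[G]$. (Our $L(E,\psi,s)$ is the $L$-function of $\check\psi$ when geometric Frobenius elements are used.)

One convention must be specified. The identification of $H^2$ with the dual Selmer group is canonical up to a universal sign, which is immaterial for projective Mordell-Weil groups but not here. The Bockstein homomorphism for $\Gamma$ induces the cyclotomic $p$-adic height up to this sign \cite[\S11.3]{Nek}. We fix the sign so that it induces the height $h_p$ in the normalisation of Perrin-Riou's formula \eqref{PR} below. The proof shows that with the opposite sign the conjectured equality would fail already for cyclic fields of degree $p$.

By Theorem~\ref{mc} there is a unit $w$ with $\cL_\Sigma(\rho)=\det\rho(w)\det\rho(\theta)$. For irreducible $\psi\neq\eins$ one has $\det\psi(\lambda)=\det\psi(\theta)$, so
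\begin{equation}\label{ratio}
\varepsilon_p(\psi)\,\cL^\star(\psi)=\det\psi(w)\det\psi(\lambda).
\end{equation}
By (a), $\varepsilon_p$ is the determinant of a unit. So it remains to prove \eqref{ratio} for $\psi=\eins$.

Let $\theta_1(T)$ and $w_1(T)$ be the images of $\theta$ and $w$ over $\ZZ_p[[\Gamma]]$. Then $\cL_p(T)=w_1(T)\det\theta_1(T)$ is the $\Sigma$-modified $p$-adic $L$-function of $E$. Let $P\in E(\QQ)$ have infinite order. The Bockstein homomorphism is the map from the kernel to the cokernel of $\theta_1(0)$ induced by $\theta_1'(0)$. Hence
\[ (\det\theta_1)'(0)=\det\eins(\lambda)\cdot h_p(P)/h_\infty(P). \]
Perrin-Riou's $p$-adic Gross-Zagier theorem \cite[Corollaire 1.8]{PR} gives
\begin{equation}\label{PR}
\cL_p'(0)=\varepsilon_p(\eins)\,\cL^\star(\eins)\cdot h_p(P)/h_\infty(P).
\end{equation}
Since $h_p(P)\neq0$, we obtain \eqref{ratio} for $\psi=\eins$. \qed

\subsection{The proof of Theorem~\ref{main}(ii)}
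Fix a non-trivial finite $p$-group $G$. By assumption $\Sel_p(E/\QQ)$ has order $p$. So the dual Selmer group over any admissible field is presented by a single element $\theta$ of the augmentation ideal. By Theorem~\ref{mc} we must find admissible $G$-extensions for which $\psi(\theta)$ is invertible for all irreducible $\psi\neq\eins$.

Call a homomorphism $\eta\colon G_\QQ\to\FF_p$, ramified only at neutral primes, \emph{null} if $\theta$ vanishes at the character $\zeta_p^\eta$. Thus $0$ is null.

\begin{lemma}\label{dense}
There is a sequence of neutral primes $q_a\equiv1\bmod|G|$, each a $p$-th power modulo the others, with the following property. Let $\eta_a$ have order $p$ and conductor $q_a$. Given $a_0$ and $D$ there is $a_1$ such that any $D$ polynomials of degree at most $D$ on $\bigoplus_{a_0<a\leq a_1}\FF_p\eta_a$ that vanish at $0$ have a common zero that is not null.
\end{lemma}

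We first deduce the theorem. Choose a central series $1=Z_0\subset\dots\subset Z_k=G$ with factors of order $p$, and elements $z_i\in Z_i\setminus Z_{i-1}$. We choose consecutive blocks of indices $R_1,\dots,R_k$ as follows. Let $c_i\geq c_{i-1}$ be an integer exceeding the valuation of $\theta$ at every non-null character spanned by the earlier blocks. Then take for $R_i$ the block given by Lemma~\ref{dense}, with $D$ sufficiently large in terms of $G$ and $c_i$.

Let $P$ be the quotient of the free pro-$p$ group on generators $x_a$, for $a\in\bigcup R_i$, by the intersection of the kernels of its homomorphisms to $G$. This is a finite group of exponent dividing $|G|$. The $\eta_a$ define a surjection from $G_\QQ$ onto its Frattini quotient, and the restriction at $q_a$ lifts to $\langle x_a\rangle$. By Lemma~\ref{embed} it lifts to an admissible $P$-extension. Let $\theta\in\ZZ_p[P]$ be the corresponding element.

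Given integers $0\leq n_a<p$, let $\varphi_i\colon P\to G$ send $x_a$ to $z_j^{n_a}$ for $a\in R_j$ with $j\leq i$, and to $1$ for the later blocks. We choose the $n_a$ block by block so that $\eta^{(i)}=\sum_{a\in R_i}n_a\eta_a$ is not null and
\begin{equation}\label{close}
\varphi_i(\theta)\equiv\varphi_{i-1}(\theta)\pmod{p^{c_i}}.
\end{equation}
To see that this is possible, expand $\theta$ in the $x_a-1$. A fixed power of the augmentation ideal of $\ZZ_p[G]$ is divisible by $p^{c_i}$. So modulo $p^{c_i}$ each coefficient of $\varphi_i(\theta)-\varphi_{i-1}(\theta)$ is an integer-valued polynomial $f$ in the $n_a$, $a\in R_i$, with $f(0)=0$ and with degree bounded in terms of $G$ and $c_i$. The condition $p^{c_i}\mid f$ says that $\binom{f}{p^e}\equiv0\bmod p$ for all $e<c_i$. On $\{0,\dots,p-1\}^{R_i}$ these are polynomial equations over $\FF_p$ of bounded number and degree. So Lemma~\ref{dense} applies.

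Each $\eta^{(i)}$ is non-zero, so $\varphi_k$ is surjective and defines an admissible $G$-extension. Let $\psi\neq\eins$ be irreducible and let $i$ be least with $\psi(z_i)\neq1$. Then $\psi(z_i)$ is a scalar, and $\psi\circ\varphi_i$ is a multiple of a conjugate of the character $\zeta_p^{\eta^{(i)}}$. So $\psi(\varphi_i(\theta))$ is a non-zero scalar. By \eqref{close} for the later blocks, $\psi(\varphi_k(\theta))$ is invertible. Starting from later and later indices gives infinitely many fields. \qed

\begin{proof}[Proof of Lemma~\ref{dense}]
We begin with an obstruction to enlarging a space of null characters. Let $V$ be such a space, of dimension $n$. Let $F_V$ be the field that it cuts out and $\Delta$ its group. Then $\theta=0$ in $\ZZ_p[\Delta]$, so $\Sel_p(E/F_V)$ is free of rank one over $\FF_p[\Delta]$. Let $x$ be a cocycle representing a generator.

Lift each $\delta\in\Delta$ to an element of $G_\QQ$ that acts trivially on $E[p]$, and let $y_\delta$ be the conjugate of $x$ by this lift. The class of $x\cup y_\delta$ in $H^2(F_V,\mu_p)$ is locally trivial, so $x\cup y_\delta=d\epsilon_\delta$ for a cochain $\epsilon_\delta$. All these cochains factor through a finite Galois extension of $\QQ$ containing $F_V(E[p])$. Let $S_V$ be the set of primes that ramify in it. Identify $\mu_p$ with $\FF_p$. For $g\in G_{F_V}$ acting as $-1$ on $E[p]$, put
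\[ h_V(g)=\Bigl(\sum_{\sigma\in\Delta}\epsilon_\delta(\sigma g^2\sigma^{-1})\Bigr)_\delta\in\FF_p^{(p^n+1)/2}, \]
where $\delta$ runs over representatives of $\Delta$ modulo inversion.

The map $h_V$ is surjective on each coset of the commutator subgroup of $G_{F_V(E[p])}$. Indeed the conjugates of $x$ are independent, so $a\mapsto(x(\sigma a\sigma^{-1}))_\sigma$ maps $G_{F_V(E[p])}$ onto $E[p]^\Delta$. Replacing $g$ by $g[a,b]$ changes $\epsilon_\delta(g^2)$ by
\[ \pm2\bigl(\langle x(a),y_\delta(b)\rangle-\langle x(b),y_\delta(a)\rangle\bigr), \]
where the brackets denote the Weil pairing. Let the image of $a$ be supported at $1$ and that of $b$ at $\delta_0$, with values forming a basis of $E[p]$. Then exactly the coordinate of $h_V$ indexed by $\delta_0^{\pm1}$ changes.

Now let $\eta=\sum n_a\eta_a$, where each $q_a$ lies outside $S_V$, splits in $F_V$ and has Frobenius $-1$ on $E[p]$, and each $\eta_a$ is locally trivial at $S_V$. We claim that if $V+\FF_p\eta$ consists of null characters, then
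\begin{equation}\label{obst}
\sum_an_ae_a\,h_V(\Fr_{q_a})=0
\end{equation}
for certain constants $e_a\in\FF_p^\times$.

The $p$-Selmer group over the larger field is again free, so $x$ is a corestriction from it. By Shapiro's lemma $x$ lifts to a Selmer class with coefficients in the extension of $E[p]$ by itself that $\eta$ defines. This gives a cochain $\xi$ with $d\xi=-\eta\cup x$. Consider the $2$-cocycle $\xi\cup y_\delta-\eta\cup\epsilon_\delta$. Above $S_V$ its invariant is zero, since there $\eta=0$ and both $\xi$ and $y_\delta$ lie in the Kummer image. At the other places not above the $q_a$ all the cochains are unramified. At a place above $q_a$, pass to the unramified quadratic extension. There $x$ and $y_\delta$ vanish identically and $\epsilon_\delta$ is an unramified homomorphism. So the invariant is $n_ae_a\epsilon_\delta(\Fr^2)$, where $e_a\neq0$ depends only on $\eta_a$ and the chosen Frobenius at $q_a$. The sum of the invariants is zero, and this is \eqref{obst}.

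We now choose the $q_a$ successively, with Frobenius $-1$ on $E[p]$. There are countably many pairs consisting of a finite null space $V$ spanned by combinations of the $\eta_a$ and a vector in the target of $h_V$. We arrange that for each pair infinitely many $q_a$ satisfy the conditions preceding \eqref{obst} and have $h_V(\Fr_{q_a})$ equal to that vector. This is possible by Chebotarev's theorem. Indeed all the other conditions, including those in the statement, ask that $q_a$ split in an abelian $p$-extension of $\QQ(\mu_p)$, and they are unaffected by commutators.

Suppose that the conclusion fails for some $a_0$ and $D$. By compactness there are then $D$ polynomial functions of degree at most $D$ on $\bigoplus_{a>a_0}\FF_p\eta_a$ whose common zero set $\mathcal Z$ contains $0$ and consists of null characters. If $V\subseteq\mathcal Z$ is a subspace of dimension $n$, the condition $V+\FF_p\eta\subseteq\mathcal Z$ is the vanishing of $O(n^D)$ polynomials in $\eta$, of degree at most $D$ and without constant term. By the Chevalley-Warning theorem it has a non-zero solution in every subspace of dimension greater than a bound that is $O(n^D)$.

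In particular $\mathcal Z$ contains subspaces $V$ of every dimension. Take $n$ so large that $(p^n+1)/2$ exceeds this bound. Choose indices $a>a_0$ for which the $q_a$ satisfy the conditions preceding \eqref{obst} and the vectors $h_V(\Fr_{q_a})$ form a basis. Some non-zero $\eta$ in the span of these $\eta_a$ has $V+\FF_p\eta\subseteq\mathcal Z$. This contradicts \eqref{obst}.
\end{proof}

\subsection{An example}
The curve $E\colon y^2+y=x^3-x$ has conductor and discriminant $37$, analytic rank one and trivial Tate-Shafarevich group. Its representation modulo $5$ is surjective and $a_5=-2$, so (a)--(c) hold for $p=5$. The $5$-adic height of the generator $(0,0)$ is computed in \cite{MST} and is non-zero. Theorem~\ref{main} therefore gives the following unconditional statement.

\begin{corollary}
For this curve, every non-trivial finite $5$-group $G$ is the Galois group of infinitely many extensions $F/\QQ$ such that $E(F)$ has rank one, $\sha(E_F)$ is finite and eTNC$_5$ holds for $\bigl(h^1(E_{/F})(1),\ZZ[G]\bigr)$.
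\end{corollary}

\end{document}
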